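# Siegel domains for polynomial diffeomorphisms of $\mathbb C^2$ can have smooth boundary and any shape

Claude

*Autonomous unpublished manuscript*

**§0. Introduction.** The Fatou set of a holomorphic map is the largest open set on which its iterates form a normal family, and the Julia set is what remains. One may ask for smoothness of the whole Julia set, or only of the part which bounds a given Fatou component. In dimension 1 the two questions have different answers. By a theorem of Fatou, a Julia set which is a smooth curve lies in a circle. But Avila, Buff and Chéritat [ABC1], following examples of Pérez-Marco for germs, found quadratic polynomials $e^{2\pi i\alpha}z+z^2$ whose Siegel disk is bounded by a $C^\infty$ curve. It is also known exactly when this polynomial has a Siegel disk: Bruno's condition on $\alpha$ is sufficient [Br], and Yoccoz [Y] proved it necessary.

For polynomial diffeomorphisms of $\mathbb C^2$ with positive entropy, the first question has been settled. Bedford and Kim showed that the forward Julia set $J^+$ is neither $C^1$ smooth [BK1] nor semianalytic [BK2]. Cantat and Dujardin [CD] showed that no slice of it is even a rectifiable curve. The boundary of an attracting basin is all of $J^+$ [BS], so these results also cover basins. They do not cover the bounded Fatou components of volume preserving maps.

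For $\alpha\in\mathbb T^n=\mathbb R^n/\mathbb Z^n$, set $\lambda_j=e^{2\pi i\alpha_j}$ and $\Lambda_\alpha=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$. We call $\alpha$ *nonresonant* if $m\cdot\alpha\notin\mathbb Z$ for all $m\in\mathbb Z^n-\{0\}$. For $n=2$, the quadratic Hénon map
$$f_\alpha(x,y)=\big(y,\ y^2+(\lambda_1+\lambda_2)y-\lambda_1\lambda_2x\big)$$
fixes the origin with multipliers $\lambda_1,\lambda_2$. If $\alpha$ is nonresonant and $f_\alpha$ is linearizable there, the Fatou component $\Omega_\alpha$ of the origin is called a *Siegel domain*. It is biholomorphic to a bounded pseudoconvex Reinhardt domain containing $0$ (see [BS] or Lemma 1.2). Such domains have infinitely many moduli, and it has been asked which of them occur, for instance whether the ball or the bidisk does (see [B]). We show that all of them do.

**Theorem 1.** *Let $D\subset\mathbb C^2$ be a bounded pseudoconvex Reinhardt domain containing $0$. For a dense set of $\alpha\in\mathbb T^2$, there is a biholomorphism $D\to\Omega_\alpha$ which conjugates $\Lambda_\alpha$ to $f_\alpha$ and extends to a $C^\infty$ embedding of a neighborhood of $\overline D$. When $D$ is the ball, $\Omega_\alpha$ may be taken to be strongly convex, with $C^\infty$ boundary.*

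Thus $J^+$ can contain a smooth 3-sphere which bounds a Fatou component. The boundary cannot be real analytic (Proposition 1.3). We prove Theorem 1 in $\mathbb C^n$, for a family of quadratic automorphisms.

Our method also bears on the existence of Siegel domains. Let $\omega(N)$ be the minimum of $|\lambda^\nu-\lambda_i|$ over $1\le i\le n$ and $\nu\in\mathbb N^n$ with $2\le|\nu|\le N$. Bruno's condition is
$$\sum_{p\ge0}2^{-p}\log\frac1{\omega(2^{p+1})}<\infty .\tag{0.1}$$
It implies that every germ with linear part $\Lambda_\alpha$ is linearizable ([Br], [P]). Whether it is also necessary when $n\ge2$ is an old question (see [H], [MY]). It is not.

**Theorem 2.** *For each $n\ge2$ there is a dense set of nonresonant $\alpha\in\mathbb T^n$ for which (0.1) fails, and yet every holomorphic germ of $(\mathbb C^n,0)$ with linear part $\Lambda_\alpha$ is linearizable. In particular, a quadratic Hénon map can have a Siegel domain whose multipliers violate Bruno's condition.*

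Both theorems rest on one fact. A near resonance $\lambda^k\approx1$ costs the domain of linearization essentially only a cap $\{|z^k|\ge{\rm const}\}$. For Theorem 1 we remove caps until $D$ is left. For Theorem 2 we remove caps whose depths have infinite sum, but which point in many different directions.

The passage to a limit of successively smaller Siegel domains is taken from [ABC1], and the use of Lipschitz dependence on the rotation number is in the spirit of [ABC2]. The order doubling scheme in §2 is the classical one of Bruno and Rüssmann. The idea of charging a small divisor only to its own direction appears in work of Argentieri and Corsi [AC], who formulate a weakened Bruno condition for diffeomorphisms of the torus. We know of no earlier example as in Theorem 1 or Theorem 2. We do not determine the optimal replacement for (0.1).

**§1. The domain of linearization.** Throughout, $n\ge2$. We use the maximum norm on $\mathbb C^n$ and $\mathbb T^n$, but $|m|=\sum|m_i|$ for $m\in\mathbb Z^n$. We write $\|t\|$ for the distance from $t$ to $\mathbb Z$. For $r\in(0,\infty)^n$, let $\Delta(r)=\{|z_i|<r_i,\ 1\le i\le n\}$.

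We say that $\alpha$ is *Diophantine* if $\|m\cdot\alpha\|\ge c|m|^{-\tau}$ for some $c,\tau>0$ and all $m\ne0$. A *weight* is a vector $m=\nu-e_i$ with $\nu\in\mathbb N^n$, $|\nu|\ge2$. Its entries have positive sum, and $|\lambda^\nu-\lambda_i|\ge4\|m\cdot\alpha\|$.

Let $g$ be a germ fixing $0$ with linear part $\Lambda=\Lambda_\alpha$, where $\alpha$ is nonresonant. There is a unique formal series $\varphi(z)=z+O(|z|^2)$ with $g\circ\varphi=\varphi\circ\Lambda$, which we call the *linearizer* of $g$. Each of its coefficients depends continuously on $\alpha$ and on finitely many coefficients of $g$.

**Lemma 1.1.** *Suppose that $\varphi$ converges on a Reinhardt domain $R\ni0$, and that $g$ is holomorphic on an open set containing $\varphi(R)$. Then $\varphi$ is injective on $R$.*

*Proof.* If $\varphi(z)=\varphi(z')$, then $\varphi(\Lambda^jz)=\varphi(\Lambda^jz')$ for all $j\ge0$. The powers of $\Lambda$ are dense in the group of diagonal unitary matrices, so $\varphi(Uz)=\varphi(Uz')$ for every such $U$. The mean of $U^{-1}\varphi(Uz)$ over this group is $z$. Hence $z=z'$. ∎

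Write $\chi(t)=\prod(t-\lambda_i)=\sum_{i=0}^n\chi_it^i$, and define
$$f_\alpha(x_1,\dots,x_n)=(x_2,\dots,x_n,\ x_2^2-\chi_0x_1-\dots-\chi_{n-1}x_n).$$
This is a polynomial automorphism with Jacobian $\lambda_1\cdots\lambda_n$, and for $n=2$ it is the map of §0. Let $\Omega_\alpha$ be the component containing $0$, if there is one, of the open set where the forward iterates are locally bounded. For $n=2$ this is the Fatou component of the origin.

Near a nonresonant $\alpha$, the matrix $V=(\lambda_j^{i-1})_{i,j}$ is invertible and depends analytically on $\alpha$. From now on we use the coordinates $V^{-1}x$, in which the linear part of $f_\alpha$ is $\Lambda$. The linearizer is
$$\varphi_\alpha(z)=V^{-1}\big(u(z),u(\Lambda z),\dots,u(\Lambda^{n-1}z)\big),$$
where $u=\sum_{|\nu|\ge1} a_\nu z^\nu$ solves
$$\sum_{i=0}^n\chi_i\,u(\Lambda^iz)=u(\Lambda z)^2 .\tag{1.1}$$
The coefficients $a_\nu=a_\nu(\alpha)$ are the rational functions of $\lambda$ given by
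$$a_{e_i}=1,\qquad d_\nu a_\nu=\sum_{\nu'+\nu''=\nu}a_{\nu'}a_{\nu''},\qquad d_\nu:=\chi(\lambda^\nu)/\lambda^\nu .\tag{1.2}$$
Let $R_\alpha$ be the domain of convergence of $u$. It is a complete pseudoconvex Reinhardt domain, possibly empty. It is nonempty when $\alpha$ is Diophantine, since (0.1) then holds.

**Lemma 1.2.** *Let $\alpha$ be nonresonant.*

*(i) We have $|u|\le2^n$ on $R_\alpha$. Thus $R_\alpha$ is bounded, and $\Delta(r)\subset R_\alpha$ if and only if $|a_\nu|r^\nu\le2^n$ for all $\nu$.*

*(ii) If $R_\alpha\neq\emptyset$, then $\varphi_\alpha$ maps $R_\alpha$ biholomorphically onto $\Omega_\alpha$.*

*Proof.* Let $M$ be the maximum of $|u|$ on a closed polydisk $\overline{\Delta(r)}\subset R_\alpha$. By (1.1), $M^2\le\sum|\chi_i|M\le2^nM$. The rest of (i) follows from the Cauchy estimates.

Write $\varphi_\alpha=\varphi=\sum\varphi_\nu z^\nu$. This map is injective by Lemma 1.1, so its image is open. Since $f_\alpha^j\circ\varphi=\varphi\circ\Lambda^j$, the image lies in $\Omega_\alpha$.

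The averages $\frac1N\sum_{j<N}\lambda^{-j\nu}f_\alpha^j$ are locally bounded on $\Omega_\alpha$, uniformly in $\nu$ and $N$. At $\varphi(z)$ they converge to $\varphi_\nu z^\nu$, so by Vitali's theorem they converge on $\Omega_\alpha$. Taking $\nu=e_1,\dots,e_n$, we see that $\varphi^{-1}$ extends to a holomorphic map $\psi:\Omega_\alpha\to\mathbb C^n$. For general $\nu$ the limit is then $\varphi_\nu\psi^\nu$. Thus the terms $\varphi_\nu z^\nu$ are bounded at each point of $\psi(\Omega_\alpha)$.

The function $\det D\varphi$ is $\Lambda$-invariant and hence equal to $1$. So $\det D\psi=1$, and $\psi(\Omega_\alpha)$ is open. By Abel's lemma $\psi(\Omega_\alpha)\subset R_\alpha$, and by analytic continuation $\varphi\circ\psi$ is the identity of $\Omega_\alpha$. ∎

We will use the following consequence of (i). If $\alpha_j\to\alpha$, all being nonresonant, and if $\Delta(r)\subset R_{\alpha_j}$ for all $j$, then $\Delta(r)\subset R_\alpha$ and $\varphi_{\alpha_j}\to\varphi_\alpha$ locally uniformly on $\Delta(r)$.

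**Proposition 1.3.** *The boundary of a Siegel domain $\Omega_\alpha$ is not a real analytic submanifold.*

*Proof.* By [DF], an automorphism of a bounded pseudoconvex domain with real analytic boundary extends holomorphically to a neighborhood of the closure. Suppose that $\Omega_\alpha$ has such a boundary. For a diagonal unitary matrix $U$, set $g_U=\varphi_\alpha\circ U\circ\varphi_\alpha^{-1}$. Let $A_p$ be the set of $U$ for which $g_U$ extends to the $1/p$-neighborhood of $\Omega_\alpha$ and is bounded there by $p$.

The sets $A_p$ are closed by Montel's theorem, so by Baire's theorem one of them has interior. Finitely many translates $\Lambda^iA_p$, $0\le i\le I$, then cover the group. Every iterate of $f_\alpha$ therefore has the form $f_\alpha^i\circ g_U$ with $i\le I$ and $U\in A_p$. So the iterates are bounded on a neighborhood of $\overline{\Omega}_\alpha$, contrary to the definition of $\Omega_\alpha$. ∎

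**§2. Small divisors and their directions.** We compare the linearizers of two nearby maps. Fix a nonresonant $\alpha$, an open set $W\ni0$, and a compact set $W_0\subset W$. Let $g_j,g_j':W\to\mathbb C^n$ be holomorphic maps fixing $0$, with linear parts $\Lambda_{\beta_j}$ and $\Lambda_{\beta_j'}$. We assume that $\beta_j,\beta_j'$ are nonresonant and tend to $\alpha$, and that
$$|g_j-g_j'|\le\varepsilon_j\ \text{ on }W,\qquad 0<\varepsilon_j\to0 .$$
Let $\varphi_j,\varphi_j'$ be the linearizers, and let $h_j$ be the formal series $\varphi_j^{-1}\circ\varphi_j'$. We write "$h_j\to{\rm id}$ on $\Delta(r)$" if on each compact subset of $\Delta(r)$ the series $h_j$ converges for large $j$ and tends uniformly to the identity.

Fix $c,\tau>0$, and call a weight $m$ *good* for the index $j$ if
$$\|m\cdot\beta_j'\|\ge c\,\varepsilon_j|m|^{-\tau}.$$

**Proposition 2.1.** *Suppose that each $\varphi_j$ converges on $\Delta(r)$ and maps it into $W_0$.*

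*(a) If all weights are good, then $h_j\to{\rm id}$ on $\Delta(r)$.*

*(b) If $h_j\to{\rm id}$ on $\Delta(s)$, and every weight which is not good satisfies $r^m\le s^m$, then $h_j\to{\rm id}$ on $\Delta(r)$.*

*(c) Let $b>0$ and $K_j>0$. If every weight which is not good satisfies $\sum m_i\ge K_j$ and $\|m\cdot\beta_j'\|\ge c\,\varepsilon_je^{-bK_j}|m|^{-\tau}$, then $h_j\to{\rm id}$ on $\Delta(e^{-4b}r)$.*

In each case it follows that, for large $j$, $\varphi_j'=\varphi_j\circ h_j$ converges on any given relatively compact subpolydisk and maps it into $W_0$.

*Proof.* It suffices to prove the conclusion along a subsequence of any given subsequence. So we may assume that $\varphi_j$ converges locally uniformly on $\Delta(r)$. The limit is tangent to the identity, so it is injective by Lemma 1.1 and Hurwitz's theorem.

Fix $\theta<1$. For large $j$, the map $\varphi_j^{-1}$ is defined and uniformly Lipschitz on balls of a fixed radius about the points of $\varphi_j(\Delta(\theta r))$. Also $|g_j'\circ\varphi_j-\varphi_j\circ\Lambda_{\beta_j}|\le\varepsilon_j$. Hence $F_j=\varphi_j^{-1}\circ g_j'\circ\varphi_j$ is defined on $\Delta(\theta r)$ and differs from $\Lambda_{\beta_j}$ by $O(\varepsilon_j)$. By the Cauchy estimates, so does its linear part $\Lambda_{\beta_j'}$.

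Since $\theta$ is arbitrary, we may replace $r,s$ by $\theta r,\theta s$. Dropping the index $j$ and writing $\Lambda=\Lambda_{\beta'}$, we now have
$$F=\Lambda+P,\qquad P=O(|z|^2),\qquad|P|\le C\varepsilon\ \text{ on }\Delta(r),$$
and $h$ is the linearizer of $F$. Because $\alpha$ is nonresonant, each coefficient of $h-{\rm id}$ tends to $0$ as $j\to\infty$. In case (b), $h$ and $(Dh)^{-1}$ are uniformly bounded on $\Delta(s)$ for large $j$.

Let $h_{\le N}$ be the Taylor polynomial of degree $N$, and let $\|\cdot\|_t$ be the $C^1$ norm on $\Delta(tr)$. Fix $t_0<1$ and $0<\kappa<\min(\frac12,(1-t_0)\min r_i)$. Put $B_N=bK$ if we are in case (c) and $2N>K$, and put $B_N=0$ otherwise. In cases (a) and (b) we set $b=0$. We claim that there are constants $C,A$, independent of $j$, $N$ and $t\le t_0$, such that
$$\|h_{\le N}-{\rm id}\|_t\le\kappa\quad\Longrightarrow\quad|h_\nu|(tr)^\nu\le CN^Ae^{B_N}\ \text{ for }N<|\nu|\le2N.\tag{2.1}$$

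To prove this, set $H=h_{\le N}$, $w=h-H$, $\xi=(Dh)^{-1}w$ and $E=F\circ H-H\circ\Lambda$. The series $w,\xi,E$ vanish to order $N+1$. Since $\Lambda H-H\circ\Lambda$ has degree at most $N$, $E$ is the part of $P\circ H$ of degree greater than $N$.

Let $\equiv$ denote equality of the terms of degree at most $2N$. Expanding $F(h-w)$ and using $F\circ h=h\circ\Lambda$, we find $E\equiv w\circ\Lambda-(DF\circ h)w$. We also have $(DF\circ h)Dh=(Dh\circ\Lambda)\Lambda$ and $Dh-DH=O(|z|^N)$. Therefore
$$\xi\circ\Lambda-\Lambda\xi\equiv(DH\circ\Lambda)^{-1}E,\qquad w\equiv DH\,\xi.\tag{2.2}$$
Under the hypothesis of (2.1), $H$ maps $\Delta(tr)$ into $\Delta(r)$, and $DH$ and its inverse are bounded there by $2$. By the Cauchy estimates, the coefficient of $z^\nu$ in $(DH\circ\Lambda)^{-1}E$ is at most $C\varepsilon N^n(tr)^{-\nu}$ for $|\nu|\le 2N$.

Consider the coefficient $\xi_{i,\nu}$ of $z^\nu$ in the $i$-th component of $\xi$, and let $m=\nu-e_i$. In (2.2) it is multiplied by a factor of modulus at least $4\|m\cdot\beta'\|$. If $m$ is good, or if we are in case (c), this gives
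$$|\xi_{i,\nu}|(tr)^\nu\le CN^{n+\tau}e^{B_N}.\tag{2.3}$$
Here we used that in case (c), a weight which is not good can occur only when $2N>K$.

In case (b), if $m$ is not good, we do not divide. The formula $\xi=(Dh)^{-1}w$ and the Cauchy estimates on $\Delta(s)$ give $|\xi_{i,\nu}|s^\nu\le CN^n$. From $r^m\le s^m$ we get $r^\nu\le(r_i/s_i)s^\nu$, so (2.3) holds again. The second relation in (2.2) now gives (2.1).

Set $N_p=2^pN_0$ and $t_{p+1}=t_p\exp(-N_p^{-1/2}-B_{N_p}/N_p)$. We have $\sum_pB_{N_p}/N_p\le4b$. So if $N_0$ is large, then $t_p\ge t_0^2e^{-4b}$ for all $p$. If $\|h_{\le N_p}-{\rm id}\|_{t_p}\le\kappa$, then (2.1) gives
$$\|h_{\le N_{p+1}}-h_{\le N_p}\|_{t_{p+1}}\le CN_p^{A+n+1}e^{-\sqrt{N_p}}.$$
Choose $N_0$, independently of $j$, so that the sum of these bounds is less than $\kappa/2$. For large $j$ we have $\|h_{\le N_0}-{\rm id}\|_{t_0}\le\kappa/2$, and induction gives $\|h_{\le N_p}-{\rm id}\|_{t_p}\le\kappa$ for all $p$. Thus $h$ converges on $\Delta(t_0^2e^{-4b}r)$ and is within $\kappa$ of the identity there. Since $t_0$ may be taken close to $1$ and $\kappa$ close to $0$, the proof is complete. ∎

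**§3. Resonances.** Call $k\in\mathbb N^n$ a *prime vector* if its entries are positive and $|k|$ is a prime number. The entries then have no common factor, so
$$T_k=\{\beta\in\mathbb T^n:k\cdot\beta\in\mathbb Z\}$$
is a connected subtorus. The character $\beta\mapsto m\cdot\beta$ is trivial on $T_k$ exactly when $m\in\mathbb Zk$. We give $T_k$ its Haar probability measure. First we show that each of these resonances is an obstruction for the family $f_\alpha$.

**Lemma 3.1.** *Let $k$ be a prime vector. For almost every $\beta^*\in T_k$, we have $|a_{k+e_1}(\beta)|\to\infty$ as $\beta\to\beta^*$ through nonresonant values.*

*Proof.* The factor $d_{k+e_1}$ vanishes on $T_k$. By (1.2), it suffices to show that the functions $d_\nu$, $2\le|\nu|\le|k|$, and
$$S=\sum_{\nu'+\nu''=k+e_1}a_{\nu'}a_{\nu''}$$
are nonzero almost everywhere on $T_k$. A monomial change of variables identifies $\{\lambda\in(\mathbb C^*)^n:\lambda^k=1\}$ with $(\mathbb C^*)^{n-1}$, and $T_k$ with the unit torus. Our functions are rational, so it is enough to find one point of $\{\lambda^k=1\}$ at which none of them vanishes.

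Set $p=k_1$ and $q=|k|-k_1$. Take $\lambda_1=t^{-q}$ and $\lambda_2=\dots=\lambda_n=t^p$, with $t\to+\infty$. Then $\lambda^\nu=t^{\ell(\nu)}$, where $\ell(\nu)=p|\nu|-|k|\nu_1$. In particular $\lambda^k=1$, and
$$d_\nu=(1-t^{-q-\ell(\nu)})(t^{\ell(\nu)}-t^p)^{n-1}.$$
If $\ell(\nu)$ equals $p$ or $-q$, then $|\nu|\equiv1$ modulo $|k|$. This does not happen for $2\le|\nu|\le|k|$, so these $d_\nu$ are nonzero.

Put $\sigma=(-t^p)^{n-1}$. For the same $\nu$, the quotient $\sigma/d_\nu$ tends to $1$ if $-q<\ell(\nu)<p$, and to $0$ otherwise. By (1.2) and induction, the limits $\hat a_\nu=\lim\sigma^{|\nu|-1}a_\nu$ exist for $|\nu|\le|k|$. They satisfy $\hat a_{e_i}=1$ and, for $|\nu|\ge2$,
$$\hat a_\nu=\sum_{\nu'+\nu''=\nu}\hat a_{\nu'}\hat a_{\nu''}\ \text{ if }-q<\ell(\nu)<p,\qquad \hat a_\nu=0\ \text{ otherwise.}$$
So they are all nonnegative.

The integers $\lceil p(l-1)/|k|\rceil$, $1\le l\le|k|$, increase from $0$ to $p$ by steps of $0$ or $1$. We may therefore take them as the first entries of a chain $\nu^1,\dots,\nu^{|k|}=k$ in $\mathbb N^n$, where $|\nu^l|=l$ and each $\nu^{l+1}-\nu^l$ is one of the $e_i$. We have $-q<\ell(\nu^l)\le p$, with equality only for $l=1$. It follows inductively that $\hat a_{\nu^l}\ge1$. Hence $\lim\sigma^{|k|-1}S\ge\hat a_k\ge1$, and $S\ne0$ for large $t$. ∎

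Fix $c_0>0$ with $4c_0\sum_{m\ne0}|m|^{-n-1}<1$. For $0<\rho\le\frac14$, we say that $\gamma$ is a *$\rho$-neighbor* of $\beta$ if
$$|\gamma-\beta|\le\rho\quad\text{and}\quad\|m\cdot\gamma\|\ge c_0\rho|m|^{-n-1}\ \text{ for all }m\ne0.$$
In particular, $\gamma$ is Diophantine.

**Lemma 3.2.** *Every $\beta\in\mathbb T^n$ has a $\rho$-neighbor.*

*Proof.* Given $m\ne0$, choose $i$ with $m_i\neq0$. On a segment of length $2\rho$ in the $i$-th direction, $m\cdot\gamma$ runs over an interval of length $L\ge2\rho$. The proportion of this interval on which $\|m\cdot\gamma\|<\delta$ is at most $2\delta(L+1)/L\le2\delta/\rho$. Take $\delta=c_0\rho|m|^{-n-1}$ and sum over $m$. The excluded points fill less than half of the cube $\{|\gamma-\beta|\le\rho\}$. ∎

By a *direction* we mean a vector $v\in[0,1]^n$ with $\sum v_i=1$.

**Lemma 3.3.** *Let $\alpha$ be Diophantine, and let $v$ be a direction. There are prime vectors $k_j$, points $\beta_j^*\in T_{k_j}$, and constants $c,\tau>0$ such that:*

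*(i) $|k_j|\to\infty$, $k_j/|k_j|\to v$ and $\beta_j^*\to\alpha$;*

*(ii) the conclusion of Lemma 3.1 holds at $\beta_j^*$;*

*(iii) for all $j$ and $\rho$, every $\rho$-neighbor $\gamma$ of $\beta_j^*$ satisfies $\|m\cdot\gamma\|\ge c|m|^{-\tau}$ for all $m\notin\mathbb Zk_j$.*

*Proof.* We start with a remark about a single vector $m\ne0$. Suppose that
$$\|m\cdot\beta\|\ge c|m|^{-\tau},\qquad|\gamma-\beta|\le\rho,\qquad\|m\cdot\gamma\|\ge c_0\rho^n|m|^{-n-1}.$$
Then $\|m\cdot\gamma\|\ge c'|m|^{-\tau'}$, with $c',\tau'$ independent of $\rho$ and $m$. Indeed, if $\rho\le\frac c2|m|^{-\tau-1}$, this follows from the first two inequalities. Otherwise it follows from the third.

As $|k|\to\infty$, the Haar measure of $T_k$ tends weakly to that of $\mathbb T^n$, because its Fourier coefficients vanish outside $\mathbb Zk$. Take $\rho_j\to0$. We may choose a prime vector $k_j$, with $|k_j|\ge j$ and $k_j/|k_j|$ within $1/j$ of $v$, such that $\{\beta\in T_{k_j}:|\beta-\alpha|<\rho_j\}$ has measure greater than $\rho_j^n$.

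For $m\notin\mathbb Zk_j$, the function $m\cdot\beta$ is uniformly distributed modulo $1$ on $T_{k_j}$. So the set where $\|m\cdot\beta\|<c_0\rho_j^n|m|^{-n-1}$ for some such $m$ has measure less than $\rho_j^n/2$. Choose $\beta_j^*$ outside this set, within $\rho_j$ of $\alpha$, and satisfying (ii). We obtain (iii) by applying the remark twice, first to the pair $\alpha,\beta_j^*$ and then to the pair $\beta_j^*,\gamma$. ∎

**§4. Cutting a Siegel domain.** For a direction $v$, set $M_v(z)=\prod|z_i|^{v_i}$, with $0^0=1$. The next lemma removes a prescribed point from $R_\alpha$ and keeps a prescribed compact set.

**Lemma 4.1.** *Let $\alpha$ be Diophantine, let $Q\subset R_\alpha$ be compact, and let $s\in(0,\infty)^n$. Suppose that $M_v<M_v(s)$ on $Q$ for some direction $v$. Then there are Diophantine $\alpha_j\to\alpha$ such that $Q\subset R_{\alpha_j}$, $\varphi_{\alpha_j}\to\varphi_\alpha$ uniformly on $Q$, and $\Delta(s)\not\subset R_{\alpha_j}$.*

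*Proof.* We may assume that $\Delta(s)\subset R_\alpha$, for otherwise we take $\alpha_j=\alpha$. Cover $Q$ by finitely many polydisks $\Delta(r)\subset R_\alpha$ with $M_v(r)<M_v(s)$. Fix $\theta<1$ such that $M_v(r)<M_v(\theta s)$ for each of them. Let $k_j$ and $\beta_j^*$ be given by Lemma 3.3. For large $j$, each of our radii satisfies
$$r^{k_j}\le(\theta s)^{k_j}.\tag{4.1}$$

We now approach the resonance in geometric steps. Set $\delta_j=|\beta_j^*-\alpha|>0$ and $\gamma_{j,0}=\alpha$. For $p\ge1$, let $\gamma_{j,p}$ be a $2^{-p}\delta_j$-neighbor of $\beta_j^*$. By Lemma 3.3(ii) and Lemma 1.2(i), there is a first $p=p(j)\ge1$ such that $\Delta(s)\not\subset R_{\gamma_{j,p}}$. Put $\alpha_j=\gamma_{j,p}$ and $\beta_j=\gamma_{j,p-1}$. Both tend to $\alpha$, and
$$\Delta(s)\subset R_{\beta_j},\qquad|\alpha_j-\beta_j|\le3\cdot2^{-p}\delta_j .$$

By Lemma 1.2(i), there is a closed ball $W_0$ containing $\varphi_\beta(R_\beta)$ for all nonresonant $\beta$ near $\alpha$. Let $W$ be a larger open ball. On $W$, the map $f_\beta$ is Lipschitz in $\beta$.

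First apply Proposition 2.1(a) on $\Delta(s)$, with $g_j=f_{\beta_j}$, $g_j'=f_{\alpha_j}$ and $\varepsilon_j=C2^{-p}\delta_j$. All weights are good, with constants independent of $j$, because $\alpha_j$ is a $2^{-p}\delta_j$-neighbor. We conclude that $\Delta(\theta s)\subset R_{\alpha_j}$ for large $j$. By the remark after Lemma 1.2, it follows that $\varphi_\alpha^{-1}\circ\varphi_{\alpha_j}\to{\rm id}$ on $\Delta(\theta s)$.

Next apply Proposition 2.1(b), with $g_j=f_\alpha$, $g_j'=f_{\alpha_j}$ and $\varepsilon_j=C\delta_j$. By Lemma 3.3(iii), all weights outside $\mathbb Zk_j$ are good. A weight in $\mathbb Zk_j$ is a positive multiple of $k_j$, so it satisfies $r^m\le(\theta s)^m$ by (4.1). Hence $\varphi_\alpha^{-1}\circ\varphi_{\alpha_j}\to{\rm id}$ on each of the polydisks $\Delta(r)$ which cover $Q$. ∎

**Proposition 4.2.** *Let $\alpha$ be Diophantine, and let $D\ni0$ be a pseudoconvex Reinhardt domain with $\overline D\subset R_\alpha$. There are nonresonant $\alpha'$, arbitrarily close to $\alpha$, such that $R_{\alpha'}=D$ and $\varphi_{\alpha'}=\varphi_\alpha+\eta$ on $D$, where $\eta\in C^\infty(\mathbb C^n,\mathbb C^n)$ is arbitrarily small.*

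*Proof.* Recall that $D$ is complete and logarithmically convex. Let $s_1,s_2,\dots$ be dense in $(0,\infty)^n-\overline D$. The point $\log s_p$ is strictly separated from the convex set $\log D$ by a linear functional. Its coefficients are nonnegative, since $D$ is complete. So there is a direction $v_p$ with $M_{v_p}<M_{v_p}(s_p)$ on $\overline D$.

Fix $\delta>0$, a complete translation invariant metric on $C^\infty(\mathbb C^n,\mathbb C^n)$, and a small closed ball $U_0$ about $\alpha^0=\alpha$. Suppose that we have a Diophantine point $\alpha^{p-1}$ with $\overline D\subset R_{\alpha^{p-1}}$, and a closed ball $U_{p-1}$ centered there. Choose a compact neighborhood $Q\subset R_{\alpha^{p-1}}$ of $\overline D$ on which $M_{v_p}<M_{v_p}(s_p)$. Choose also a smooth function $\zeta$, supported in the interior of $Q$, which equals $1$ on $\overline D$.

By Lemma 4.1 and the Cauchy estimates, there is a Diophantine $\alpha^p$ in the interior of $U_{p-1}$ such that $Q\subset R_{\alpha^p}$, $\Delta(s_p)\not\subset R_{\alpha^p}$, and
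$$\eta_p=\zeta\cdot(\varphi_{\alpha^p}-\varphi_{\alpha^{p-1}})$$
is within $2^{-p}\delta$ of $0$. By Lemma 1.2(i), $|a_\nu(\alpha^p)|s_p^\nu>2^n$ for some $\nu$. Choose a closed ball $U_p\subset U_{p-1}$ about $\alpha^p$, of radius less than $2^{-p}$, on which this inequality persists and on which $m\cdot\beta\notin\mathbb Z$ for $0<|m|\le p$.

The limit $\alpha'$ of the $\alpha^p$ lies in every $U_p$, so it is nonresonant. By the remark after Lemma 1.2, $D\subset R_{\alpha'}$ and $\varphi_{\alpha^p}\to\varphi_{\alpha'}$ on $D$. Thus $\varphi_{\alpha'}=\varphi_\alpha+\sum\eta_p$ on $D$, and the sum is a smooth map within $\delta$ of $0$.

By the choice of $U_p$, none of the points $s_p$ lies in the open Reinhardt set $R_{\alpha'}$. So $R_{\alpha'}$ is contained in the interior of $\overline D$, which equals $D$ because $D$ is complete. ∎

*Proof of Theorem 1.* We argue in $\mathbb C^n$. Diophantine points are dense, so it suffices to work near one of them, say $\alpha$. Choose $t>0$ with $t\overline D\subset R_\alpha$, and apply Proposition 4.2 to $tD$. By Lemma 1.2, $z\mapsto\varphi_{\alpha'}(tz)$ is a biholomorphism from $D$ to $\Omega_{\alpha'}$ which conjugates $\Lambda_{\alpha'}$ to $f_{\alpha'}$. The map $\varphi_\alpha$ is an embedding of $R_\alpha$, so for small $\eta$ the extension $\varphi_\alpha+\eta$ embeds a neighborhood of $t\overline D$.

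If $D$ is the ball and $t$ is small, then $\varphi_\alpha(tD)$ is strongly convex. This property persists when $\eta$ is small in $C^2$. ∎

**§5. Bruno's condition.** We now treat all germs at once. Let $W$ be the unit polydisk, and let $\mathcal P$ be the set of holomorphic maps $P:W\to\mathbb C^n$ with $|P|\le1$ and $P=O(|z|^2)$. Every germ with linear part $\Lambda_\alpha$ is conjugate by a dilation to $\Lambda_\alpha+P$ for some $P\in\mathcal P$.

For nonresonant $\alpha$, call $\Delta(r)$ *admissible* if there is a compact set $W_0\subset W$ such that, for every $P\in\mathcal P$, the linearizer of $\Lambda_\alpha+P$ converges on $\Delta(r)$ and maps it into $W_0$. Let $R_\alpha^*$ be the union of the admissible polydisks.

If $\alpha$ is Diophantine, then $R_\alpha^*\ne\emptyset$. To see this, apply Proposition 2.1(a) to $g_j=\Lambda_\alpha$ and $g_j'(z)=\Lambda_\alpha z+jP_j(z/j)$, with $\varepsilon_j=1/j$ and an arbitrary sequence $P_j\in\mathcal P$.

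**Lemma 5.1.** *Let $\alpha$ be Diophantine, let $Q\subset R_\alpha^*$ be compact, and let $s\in R_\alpha^*\cap(0,\infty)^n$. Suppose that $M_v<e^{-4b}M_v(s)$ on $Q$, for some direction $v$ and some $b>0$. Then there are Diophantine $\alpha_j\to\alpha$ and vectors $k_j\in\mathbb N^n$, $|k_j|\to\infty$, such that*
$$\|k_j\cdot\alpha_j\|<e^{-b|k_j|}\qquad\text{and}\qquad Q\subset R_{\alpha_j}^* .$$

*Proof.* Set $s'=e^{-4b}s$. Cover $Q$ by finitely many admissible polydisks $\Delta(r)$ with $M_v(r)<M_v(s')$. Choose one $W_0$ which serves for these and for $\Delta(s)$.

Take $k_j,\beta_j^*$ from Lemma 3.3, and put $K_j=|k_j|$ and $\rho_j=e^{-bK_j}/(4K_j)$. Let $\alpha_j$ be a $\rho_j$-neighbor of $\beta_j^*$. Then $\alpha_j\to\alpha$, and $\|k_j\cdot\alpha_j\|\le K_j\rho_j<e^{-bK_j}$.

Let $P_j\in\mathcal P$ be any sequence, and set $g_j=\Lambda_\alpha+P_j$ and $g_j'=\Lambda_{\alpha_j}+P_j$. We are in the setting of §2, with $\varepsilon_j\le1$ for large $j$. The weights outside $\mathbb Zk_j$ are good by Lemma 3.3(iii). Any other weight $m$ is a positive multiple of $k_j$. So for large $j$ it satisfies
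$$\sum m_i\ge K_j,\qquad\|m\cdot\alpha_j\|\ge\tfrac{c_0}4e^{-bK_j}|m|^{-n-2},\qquad r^m\le(s')^m .$$
Proposition 2.1(c), applied on $\Delta(s)$, shows that $h_j\to{\rm id}$ on $\Delta(s')$. Part (b) then shows that $h_j\to{\rm id}$ on each $\Delta(r)$.

Choose $\theta<1$ so that the polydisks $\Delta(\theta r)$ still cover $Q$. For large $j$, the linearizer of $g_j'$ converges on them and maps them into $W_0$. Since the sequence $P_j$ was arbitrary, they are admissible for $\alpha_j$ when $j$ is large. ∎

*Proof of Theorem 2.* For $0\le t\le\frac12$, define
$$\sigma(t)=(e^{t-t^2},e^{-t-t^2},1,\dots,1),\qquad v(t)=(\tfrac12+t,\tfrac12-t,0,\dots,0).$$
A direct computation gives
$$M_{v(t)}(\sigma(t'))=e^{-(t-t')^2}M_{v(t)}(\sigma(t)).\tag{5.1}$$
Set $\Gamma_p=\{\mu_p\sigma(t):0\le t\le\frac12\}$, where $\mu_{p+1}=\mu_pe^{-1/(4p^2)}$. Start from any Diophantine point, and take $\mu_1>0$ so small that its domain $R^*$ contains $\Gamma_1$. The $\mu_p$ decrease to a limit $\mu>0$.

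We modify the rotation vector in rounds. At the start of round $p$ we have $\Gamma_p\subset R^*$, and hence also $\Gamma_{p+1}\subset R^*$. Put $t_i=i/(2p)$ and
$$Q_i=\Gamma_{p+1}\cup\{\mu_p\sigma(t_l):i<l\le p\},\qquad0\le i\le p,$$
so that $Q_0\subset R^*$. For $i=1,\dots,p$ in turn, apply Lemma 5.1 with
$$Q=Q_i,\qquad s=\mu_p\sigma(t_i)\in Q_{i-1},\qquad v=v(t_i),\qquad b=\frac1{20p^2}.$$
This is permitted, because (5.1) gives $M_v\le e^{-1/(4p^2)}M_v(s)<e^{-4b}M_v(s)$ on $Q_i$. After the last of these steps $Q_p=\Gamma_{p+1}\subset R^*$, and the next round can begin.

Number all the steps consecutively. Step $j$ uses a number $b_j$ and produces a Diophantine point $\alpha^j$ and a vector $k_j$ with
$$\|k_j\cdot\alpha^j\|<e^{-b_j|k_j|}.\tag{5.2}$$
We may require $|k_j|\ge2|k_{j-1}|$. As in Proposition 4.2, we choose nested closed balls $U_j$ about $\alpha^j$, shrinking to a point, on which (5.2) persists and on which there is no resonance with $0<|m|\le j$. The limit $\alpha$ is nonresonant, is as close as we wish to the starting point, and satisfies $\|k_j\cdot\alpha\|<e^{-b_j|k_j|}$ for all $j$.

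Each $R_{\alpha^j}^*$ contains $\Delta(\mu,\dots,\mu)$. So for $P\in\mathcal P$, the linearizers of $\Lambda_{\alpha^j}+P$ are bounded by $1$ on this polydisk. Their coefficients tend to those of the linearizer of $\Lambda_\alpha+P$, which therefore converges there. Thus every germ with linear part $\Lambda_\alpha$ is linearizable.

Finally, define $q_j$ by $2^{q_j}\le|k_j|<2^{q_j+1}$. These integers are distinct. Taking $\nu=k_j+e_1$ shows that $\omega(2^{q_j+1})\le2\pi e^{-b_j|k_j|}$. Since $\omega\le2$ always, the series (0.1) is bounded below, up to an additive constant, by
$$\sum_jb_j=\sum_p\frac{p}{20p^2}=\infty .$$
So $\alpha$ does not satisfy Bruno's condition. ∎
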